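\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ass}[Thm]{Assumption}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cg}{\langle}
\newcommand{\cd}{\rangle}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[2]{\par\smallskip\noindent\underline{Step #1}: #2.\par}

\title{Lower deviations of the range of a critical branching random walk\\ by entropy minimization}
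\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the exact exponential rate of the probability that a critical branching random walk on $\Z^d$, conditioned to have $n$ vertices, visits atypically few sites. In dimension $d\ge5$ the range $R$ is typically close to $\kappa n$, and we show that the probability of $R\le bn$ is $\exp(-(I(b)+o(1))n^{(d-4)/d})$ for every $b\in(0,\kappa)$, with an explicit variational formula for $I$. In every dimension we obtain the rate for smaller ranges, and deduce the asymptotics of the Laplace transform of $R$, at speed $n^{d/(d+4)}$.

These are the branching counterparts of the ``Swiss cheese'' theorem of van den Berg, Bolthausen and den Hollander and of the Donsker--Varadhan theorem on the range. The Dirichlet energy is replaced by $\int(\Delta u)^2/u$, which is the entropic cost of modifying the branching mechanism. The upper bounds come from duality, and the lower bounds from turning competitors of the variational problem into branching random walks.
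\end{abstract}

\section{Introduction}

Two classical theorems describe how a simple random walk manages to visit few sites. Donsker and Varadhan \cite{DV} proved that the Laplace transform of its range after $n$ steps decays like $\exp(-cn^{d/(d+2)})$, where $c$ is given by the principal eigenvalue of a ball. Van den Berg, Bolthausen and den Hollander \cite{BBH} found the cost of reducing the volume of the Wiener sausage by a constant factor. For $d\geq3$ the speed is $n^{(d-2)/d}$, and the optimal path leaves microscopic holes with a non-constant density, like a Swiss cheese. We refer to \cite{Ph} for the lattice version and to \cite{Bo,Sz} for the regime between the two theorems. In all these results, the rate is the entropic cost of a drift.

\emph{We prove both theorems, with exact constants, for the critical branching random walk.} Here drifts turn out to be too expensive. The cheapest way to fold the walk is to make the branching slightly supercritical in some places and slightly subcritical in others.

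The method comes from the work of Baradat and Lavenant \cite{BL}. They identify the minimal entropy with respect to a branching Brownian motion with a problem of control for the density, in which a growth rate is penalized. One inequality is obtained from exponential martingales associated with the FKPP equation, and the other by building a modified branching mechanism out of a competitor. We use a stationary and critical version of this correspondence. The same family of martingales also lets us express the range as a function of the density.

\subsection{The branching random walk and its range}

We fix $d\ge1$ and an offspring law $q=(q_k)_{k\ge0}$.

\begin{Ass}
The law $q$ has mean $1$, variance $\sigma^2>0$ and a finite exponential moment, and $\gcd\{k:q_k>0\}=1$.
\end{Ass}

Consider a Galton--Watson tree with offspring law $q$. Put its root at $0\in\Z^d$, and put each other vertex at a uniformly chosen neighbour of the position of its parent, independently. We call $\Pb$ the resulting law, $N$ the number of vertices, $R$ the number of distinct sites visited, and $\Pb_n:=\Pb(\,\cdot\,|N=n)$.

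The typical size of $R$ was found by Le Gall and Lin \cite{LGL1,LGL2}. For $d\ge5$ there is $\kappa>0$ such that
\begin{equation}\label{eq:LLN}
R/n\longrightarrow\kappa\qquad\text{in probability under }\Pb_n .
\end{equation}
The order of $R$ is $n/\log n$ for $d=4$ and $n^{d/4}$ for $d\le3$.

The closest results on deviations concern the time spent in a prescribed set. Its tail was estimated by Angel, Hutchcroft and J\'arai \cite{AHJ} for a site, by Asselah and Schapira \cite{AS} for a ball, and by Asselah, Schapira and Sousi \cite{ASS} for a union of balls, in terms of Zhu's branching capacity \cite{Zhu}. These estimates are the analogues of the tools used to study the folding of random walks, and they hold up to constants in the exponent. See also \cite{CL,BCL} for recent limit theorems on such occupation times, and \cite{BDG} for an exactly solvable model of trees confined to an interval. To our knowledge, the rate of the lower deviations of $R$ has remained open in every dimension $d\ge2$.

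\subsection{Main results}

Let $\cD$ be the set of smooth and compactly supported probability densities on $\R^d$. With the convention $0/0=0$, we set
\begin{equation}\label{eq:J}
J(u):=\frac1{8d^2\sigma^2}\int\frac{(\Delta u)^2}{u},
\qquad\text{and, if }d\ge5,\qquad
V(u):=\int\big(1-e^{-\kappa u}\big).
\end{equation}

\begin{Thm}\label{thm:cheese}
Let $d\ge5$. For every $b\in(0,\kappa)$,
\[
\lim_{n\to\infty}n^{-(d-4)/d}\log\Pb_n(R\le bn)=-I(b),\qquad
I(b):=\inf\{J(u):u\in\cD,\ V(u)\le b\}.
\]
The function $I$ is continuous, positive and finite on $(0,\kappa)$. As $b\uparrow\kappa$, it is of order $(\kappa-b)^{4/d}$ if $d\le8$, and of order $(\kappa-b)^{(d-4)/d}$ if $d\ge8$.
\end{Thm}

The second result holds in all dimensions. Let $\rho_d$ be the supremum, over $\chi(0)\in\R$, of the length of the maximal interval of existence $[0,\rho)$ of the solution of
\begin{equation}\label{eq:ODE}
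\chi''(t)+\frac{d-1}{t}\chi'(t)+\chi(t)^2+1=0,\qquad\chi'(0)=0 .
\end{equation}
We will see that $0<\rho_d<\infty$. Calling $\omega_d$ the volume of the unit ball, we set
\[
\lambda_d:=\frac{\omega_d^{4/d}\rho_d^4}{2d^2\sigma^2}.
\]

\begin{Thm}\label{thm:small}
Let $d\ge1$. If $r_n\to\infty$, $r_n=o(n)$ and $r_n\le n^{d/4}(\log n)^{-d}$, then
\[
\lim_{n\to\infty}\frac{r_n^{4/d}}{n}\log\Pb_n(R\le r_n)=-\lambda_d .
\]
\end{Thm}

\begin{Cor}\label{cor:DV}
For all $d\ge1$ and $\beta>0$,
\[
\lim_{n\to\infty}n^{-d/(d+4)}\log\E_n\big[e^{-\beta R}\big]
=-\frac{d+4}{4}\,\beta^{4/(d+4)}\Big(\frac{4\lambda_d}{d}\Big)^{d/(d+4)} .
\]
\end{Cor}

\begin{Rem}
For $d\ge5$, the two theorems cover all the levels from $r_n\to\infty$ up to any fraction of the typical range. For $d\le4$, we do not treat the levels within a power of $\log n$ of the typical range, where the speed is at most polylogarithmic. The expectation in Corollary~\ref{cor:DV} is the probability that the whole tree avoids independent traps of density $1-e^{-\beta}$.
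\end{Rem}

\subsection{A duality argument for the rate function}

The computations of this subsection are formal, and are not used in the proofs.

\paragraph{The entropic cost.} Suppose that the $n$ vertices are spread at scale $L$ with profile $u$. A drift acting at this scale costs an entropy of order $L^{-2}$ per vertex. On the other hand, changing the mean offspring at $y$ into $1+r(y/L)/L^2$ only costs $r^2/(2\sigma^2L^4)$. Each vertex but the root is the child of another one, so the profile has to satisfy
\[
\frac1{2d}\Delta u+ru=0 .
\]
The total cost is then $nL^{-4}\int r^2u/(2\sigma^2)=nL^{-4}J(u)$. This is a stationary problem of the type studied in \cite{BL}, with a quadratic growth penalization and no transport.

\paragraph{The dual problem.} With a Lagrange multiplier $\psi$ for the constraint, we find
\begin{equation}\label{eq:dual}
J(u)=\sup_\psi\,-\!\int\cH\psi\;u,\qquad\cH\psi:=\frac1{2d}\Delta\psi+\frac{\sigma^2}2\psi^2 .
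\end{equation}
The operator $\cH$ is the scaling limit of the one appearing in the exponential martingales of the walk. It is familiar from the large deviations of super-Brownian motion \cite{IL,FGK,Sc}, and its link with a control problem without transport is derived formally in \cite[Section~6.2]{BL}.

\paragraph{The range.} In these martingales we can also use the logarithm of the probability that a slightly subcritical walk avoids a site $x$. For $d\ge5$, this shows that $\1_{\{x\text{ is not visited}\}}e^{\kappa u(x/L)}$ is essentially the final value of a martingale starting from $1$, when $L^d=n$. Summing over $x$ suggests $R\approx nV(u)$.

\subsection{Overview of the article}

Section~\ref{sec:prelim} studies the variational problems. In particular, it shows that balls are optimal for Theorem~\ref{thm:small}, although $J$ involves second derivatives. Section~\ref{sec:dual} proves an upper bound for the occupation measure by duality. As in \cite{DV,BBH}, we get compactness by folding the walk on a torus. In Section~\ref{sec:range}, we compare the range with the occupation measure, outside events of negligible probability. Section~\ref{sec:lower} builds a tree with exactly $n$ vertices out of a competitor. The main results are deduced in Section~\ref{sec:end}.

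\section{Main objects and preliminary results}\label{sec:prelim}

We first fix the notation and recall the classical facts that we need. The rest of the section is deterministic.

\subsection{Notation}

Unless otherwise stated, the positive constants $c,C$ depend only on $d$ and $q$. We write $\cg f,m\cd$ for the integral of a function $f$ against a measure $m$, and $\T_K:=\R^d/K\Z^d$. We denote by $P$ the transition operator of the simple random walk and by $p_j$ its $j$-step kernel. We set $G_\mu:=\sum_{j\ge0}(1-\mu)^jp_j$ and $G:=G_0$. For $d\ge5$ we have $G\in\ell^2(\Z^d)$. We freely use the local central limit theorem \cite[Chapter~2]{LL}.

Let $\Phi(z):=\sum_kq_kz^k$ and $\Lambda(s):=\log\Phi(e^s)=s+\sigma^2s^2/2+O(s^3)$. For $a\in(0,1+c)$, the \emph{tilt of $q$ with mean $a$} is the law proportional to $q_ke^{sk}$, where $\Lambda'(s)=a$. Its relative entropy with respect to $q$ is $(a-1)^2/(2\sigma^2)+O(|a-1|^3)$.

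We reveal the tree in breadth-first order. At step $k\le N$, the $k$-th vertex, whose position is $Y_k$, leaves the waiting list and its $\xi_k$ children enter it. We call $M_k$ the point measure of the positions of the waiting vertices, so that $M_0=\delta_0$ and $M_N=0$. All processes are frozen after step $N$.

A sequence $L=L_n$ is an \emph{admissible scale} if $L\to\infty$ and $L^4=O(n/\log^4n)$. The occupation measure and its rescaled version are
\[
\ell:=\sum_{k\le N}\delta_{Y_k},\qquad\nu:=\frac1N\sum_{k\le N}\delta_{Y_k/L}.
\]
Besides \eqref{eq:LLN}, we use two facts on conditioned trees.
\begin{itemize}
\item[(F1)] $\Pb(N=n)\sim n^{-3/2}/(\sigma\sqrt{2\pi})$, see for instance \cite{Ja}. In particular, at an admissible scale, the conditioning does not affect the rates at speed $n/L^4$.
\item[(F2)] There is $K_0$ such that, for $n$ large, all the vertices are within distance $K_0n^{1/4}$ of the root with $\Pb_n$-probability at least $1/2$. This follows from the convergence of discrete snakes \cite{JM}.
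\end{itemize}

\subsection{The energy}

For a finite positive measure $m$ on $\R^d$ or $\T_K$, we define $J(m):=\sup_\psi-\cg\cH\psi,m\cd$, where $\psi$ ranges over the smooth compactly supported functions. If $J(m)<\infty$, then replacing $\psi$ by its multiples gives $|\cg\Delta\psi,m\cd|\le C_m\|\psi\|_{L^2(m)}$. By the Riesz theorem, $\Delta m=-2d\,rm$ with $r\in L^2(m)$, and $J(m)=\cg r^2,m\cd/(2\sigma^2)$. Since $\Delta m$ is a finite measure, $m$ has a density, and we recover \eqref{eq:J}. The two definitions also agree for every nonnegative $u\in C^2_c$, because $\Delta u=0$ a.e.\ on $\{u=0\}$.

The functional $J$ is convex, $1$-homogeneous and translation invariant. It is therefore subadditive, and does not increase under convolution with a probability measure. On $\R^d$ we have $J(\lambda^du(\lambda\,\cdot))=\lambda^4J(u)$. If $w$ is smooth and compactly supported, then $J(w^4)<\infty$. The functional $V$ is nondecreasing, subadditive and Lipschitz in $L^1$. It does not increase when a density on $\R^d$ is projected on $\T_K$.

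With the full Hessian on the right-hand side, the next inequality is due to Lions and Villani \cite{LV}. We need it with the Laplacian only, and we use the refined Kato inequality as in Bochner's method.

\begin{Lem}\label{lem:gradient}
If $u$ is smooth and positive on $\T_K$, then $\int|\nabla u|^4/u^3\le C\int(\Delta u)^2/u$, where $C$ depends only on $d$.
\end{Lem}

\begin{proof}
Let
\[
A=\int\frac{(\Delta u)^2}u,\quad B=\int\frac{|D^2u|^2}u,\quad Q=\int\frac{|\nabla u|^4}{u^3},\quad
X=\int\frac{|\nabla u|^2\Delta u}{u^2},\quad Y=\int\frac{D^2u(\nabla u,\nabla u)}{u^2}.
\]
We may assume $Q>0$. Integrations by parts give $A-B=X-Y$ and $X+2Y=2Q$, so that $Y=Q-X/2$ and $B=A+Q-3X/2$. Also, $|X|\le\sqrt{AQ}$. If $d=1$, then $X=Y$ and the claim follows.

If $d\ge2$, a symmetric matrix $D$ and a unit vector $e$ satisfy $|D|^2\ge D(e,e)^2+(\operatorname{tr}D-D(e,e))^2/(d-1)$. Taking $e$ parallel to $\nabla u$ and using the Cauchy--Schwarz inequality, we get
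\[
B\ge\frac{Y^2}Q+\frac{(X-Y)^2}{(d-1)Q}\ge Q-X+\frac{Q-3X}{d-1}.
\]
Hence $Q\le(d-1)(A-X/2)+3X\le CA+C\sqrt{AQ}$.
\end{proof}

This lets us turn a competitor on a large torus into a competitor on $\R^d$.

\begin{Lem}\label{lem:cut}
Let $\eta,A>0$. There are an integer $K$ and $\delta_*>0$ with the following property. For every probability density $u$ on $\T_K$ with $J(u)\le A$, there is $v\in\cD$ such that
\[
J(v)\le J(u)+\eta,\qquad|\supp v|\le|\{u\ge\delta_*\}|+\eta,\qquad\text{and, if }d\ge5,\quad V(v)\le V(u)+\eta .
\]
\end{Lem}

\begin{proof}
Set $\delta_j:=3^{-j}K^{-d-1}$ for $1\le j\le K$, and $\delta_*:=\delta_K/2$. Convolving with the heat kernel, we get a smooth positive $\tilde u$ with $J(\tilde u)\le J(u)$ and $\|\tilde u-u\|_1\le\delta_*/K$. By Lemma~\ref{lem:gradient}, the function
\[
e:=\tilde u+(\Delta\tilde u)^2/\tilde u+|\nabla\tilde u|^4/\tilde u^3
\]
has integral at most $C(1+A)$. By averaging, we can choose $j$ and a fundamental cube such that $\int_Ee\le C(1+A)/K$. Here $E$ is the union of $\{\delta_j\le\tilde u\le2\delta_j\}$ and of the points within distance $2$ of the boundary of the cube.

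Let $\theta:\R_+\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\chi$ be a smooth cutoff supported inside the cube, equal to $1$ at distance at least $2$ from its boundary, with derivatives bounded independently of $K$. Define $w:=\chi\,\theta(\tilde u/\delta_j)$ and $v_0:=w^4\tilde u$, seen as a function on $\R^d$. Where $w>0$,
\[
\frac{(\Delta v_0)^2}{v_0}=\frac1{\tilde u}\big(w^2\Delta\tilde u+8w\nabla w\cdot\nabla\tilde u+4\tilde uw\Delta w+12\tilde u|\nabla w|^2\big)^2 .
\]
Outside $E$, the function $w$ is locally equal to $0$ or $1$. On $E$ we have $|\nabla w|\le C(1+|\nabla\tilde u|/\tilde u)$ and $|\Delta w|\le C(1+|\Delta\tilde u|/\tilde u+|\nabla\tilde u|^2/\tilde u^2)$, so the right-hand side is at most $Ce$. Therefore
\[
J(v_0)\le J(u)+C(1+A)/K,\qquad\int v_0\ge1-C(1+A)/K .
\]
Moreover $v_0\le\tilde u$, and $|\supp v_0|\le|\{\tilde u\ge2\delta_*\}|\le|\{u\ge\delta_*\}|+1/K$. The density $v:=v_0/\int v_0$ is suitable if $K$ is large.
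\end{proof}

\subsection{The two variational problems}

\begin{Prop}\label{prop:I}
Let $d\ge5$. The function $I$ is finite, nonincreasing and continuous on $(0,\infty)$. For $\kappa/2\le b<\kappa$, the ratio $I(b)/(\kappa-b)^{\max(4,d-4)/d}$ is bounded above and below by positive constants.
\end{Prop}

\begin{proof}
Dilating a fixed element of $\cD$ with finite energy, we find for each $t>0$ a density $v_t\in\cD$ with $|\supp v_t|=t$ and $J(v_t)=Ct^{-4/d}$. Since $V(v_t)\le\min(t,\kappa)$, the function $I$ is finite and $I(\kappa)=0$. For large $t$ we have $V(v_t)\le\kappa-c/t$, so $I(b)\le C(\kappa-b)^{4/d}$ near $\kappa$.

Let $v\in\cD$ with $V(v)\le b$, let $\theta\in(0,1)$, and define $\lambda>1$ by $\lambda^{-d}=1-\theta$. The density $v':=v(\lambda\,\cdot)+\theta v_{\theta b/2}$ satisfies $V(v')\le(1-\theta/2)b$ and $J(v')\le\lambda^{4-d}J(v)+C\theta(\theta b)^{-4/d}$. Hence
\[
I\big((1-\theta/2)b\big)\le I(b)+C\theta^{(d-4)/d}b^{-4/d}.
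\]
This proves the continuity, and the bound $I(b)\le C(\kappa-b)^{(d-4)/d}$ near $\kappa$.

For the lower bound, let $v\in\cD$ and $p:=d/(d-4)$. Apply Lemma~\ref{lem:gradient} to $v+\delta$ on a large torus and let $\delta\to0$. We get $\|\nabla v^{1/4}\|_4^4\le CJ(v)$, so $\|v\|_p\le CJ(v)$ by the Sobolev inequality. Now $\kappa-V(v)\le C\int\min(v,v^2)$. If $d\ge8$, then $p\le2$ and this integral is at most $\|v\|_p^{p}$. If $d\le8$, it is at most $\int v^2\le\|v\|_p^{d/4}$ by H\"older's inequality.
\end{proof}

The next statement is a Faber--Krahn inequality. We do not rearrange $J$ directly. Instead, we carry a dual function from the ball to the level sets of a competitor, in the spirit of Talenti \cite{Ta}.

\begin{Prop}\label{prop:FK}
Let $B$ be the closed centred ball of volume $1$. Then $\inf\{J(v):v\in\cD,\ \supp v\subset B\}$ is positive, finite and equal to $\lambda_d$. Moreover, $J(v)\ge\lambda_d|\supp v|^{-4/d}$ for all $v\in\cD$.
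\end{Prop}

\begin{proof}
\step1{Duality on the ball}
Call $\lambda_*<\infty$ the infimum in the statement. By convolution and scaling, it is also the infimum of $J$ over all probability measures on $B$. This set is convex and compact, and $-\cg\cH\psi,m\cd$ is linear and continuous in $m$ and concave in $\psi$. Sion's minimax theorem \cite{Si} gives
\[
\lambda_*=\sup_\psi\min_B(-\cH\psi).
\]
Taking $\psi=-t|x|^2$ on $B$ with $t$ small shows that $\lambda_*>0$.

Let $0<\lambda<\lambda_*$. Averaging over rotations, we find a radial $\psi$ with $-\cH\psi\ge\lambda$ on $B$. It is superharmonic, hence radially decreasing. It is a supersolution of $-\frac1{2d}\Delta\phi=\frac{\sigma^2}2\phi^2+\lambda$, and its constant boundary value is a subsolution lying below it. By monotone iteration \cite{Sa}, this equation has a radial solution on $B$. Conversely, if it has a solution on $B$ for some $\lambda$, then $\lambda\le\lambda_*$. The substitution
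\[
\phi(x)=\frac{\sqrt{2\lambda}}\sigma\,\chi\big((2d^2\sigma^2\lambda)^{1/4}|x|\big)
\]
turns the equation into \eqref{eq:ODE}. As $B$ has radius $\omega_d^{-1/d}$, we obtain $\lambda_*=\lambda_d$.

\step2{General supports}
By scaling, we may assume $|\supp v|\le1$. Keep $\lambda$ and $\psi$ as above, and see $\psi$ as a function of the radius. Let $v^*$ be the symmetric decreasing rearrangement of $v$. For $0<t<\max v$, set $m(t):=|\{v>t\}|$, let $B_t$ be the centred ball of volume $m(t)$, let $\rho(t)$ be its radius, and put $g(t):=\psi(\rho(t))$. The function $g$ is bounded and nondecreasing.

By Ryff's theorem \cite{Ry}, there is a function $\tilde\psi$ on $\{v>0\}$ such that $(v,\tilde\psi)$ is distributed as $(v^*,\psi)$ on $\{v^*>0\}$. It equals $g(v)$ a.e.\ outside the level sets of $v$ of positive measure, and $\Delta v=0$ a.e.\ on these. By Young's inequality,
\begin{equation}\label{eq:young}
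J(v)\ge-\frac1{2d}\int_{\{v>0\}}g(v)\Delta v-\frac{\sigma^2}2\int\psi^2v^* .
\end{equation}
The flux $f(t):=-\int_{\{v>t\}}\Delta v$ is continuous, and equals $\int_{\{v=t\}}|\nabla v|$ at regular values. Hence $f\ge0$. Since $\int\Delta v=0$, we get
\[
-\int_{\{v>0\}}g(v)\Delta v=\int f\,dg\ge\int f(t)g'(t)\,dt .
\]
For a.e.\ $t$, the coarea formula, the Cauchy--Schwarz inequality and the isoperimetric inequality give $f(t)|m'(t)|\ge|\partial B_t|^2$. As $g'(t)=|\psi'(\rho(t))||m'(t)|/|\partial B_t|$, it follows that
\[
f(t)g'(t)\ge|\psi'(\rho(t))|\,|\partial B_t|=-\int_{B_t}\Delta\psi .
\]
The integral of the right-hand side in $t$ is $-\int v^*\Delta\psi$. So \eqref{eq:young} yields $J(v)\ge-\int v^*\cH\psi\ge\lambda$.
\end{proof}

\section{Upper bound for the occupation measure: a proof by duality}\label{sec:dual}

In this short section we show that the dual formula \eqref{eq:dual} is an upper bound at the level of large deviations. We denote by $\bar\nu$ the projection of $\nu$ on $\T_K$.

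\begin{Prop}\label{prop:upper}
Let $L$ be an admissible scale and $K>0$. For every weakly closed set $\mathcal C$ of probability measures on $\T_K$,
\[
\limsup_{n\to\infty}\frac{L^4}n\log\Pb_n(\bar\nu\in\mathcal C)\le-\inf_{\mathcal C}J .
\]
\end{Prop}

\begin{proof}
For a function $\varphi$ on $\Z^d$ with small supremum norm, let $\mathcal L\varphi:=\Lambda(\log Pe^\varphi)-\varphi$. By the definition of the exploration,
\[
\exp\Big(\cg\varphi,M_k\cd-\sum_{j\le k}\mathcal L\varphi(Y_j)\Big)
\]
is a martingale under $\Pb$. At $k=n$, this gives $\E[e^{-\cg\mathcal L\varphi,\ell\cd};N=n]\le e^{\varphi(0)}$.

Take $\varphi=L^{-2}\psi(\cdot/L)$, where $\psi$ is smooth and $K$-periodic. A Taylor expansion gives $\mathcal L\varphi=L^{-4}(\cH\psi)(\cdot/L)+O(L^{-5})$ uniformly. With (F1), we deduce
\[
\E_n\big[\exp(-nL^{-4}\cg\cH\psi,\bar\nu\cd)\big]\le\exp\big(o(n/L^4)\big).
\]
If $t<\inf_{\mathcal C}J$, the compact set $\mathcal C$ is covered by finitely many open sets of the form $\{m:-\cg\cH\psi,m\cd>t\}$. We conclude by Markov's inequality.
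\end{proof}\section{From the range to the occupation measure}\label{sec:range}

The range is not a continuous function of $\nu$. The goal of this section is to replace it by such a function, up to events whose probability is negligible at speed $n/L^4$. We first introduce the martingales that we use. We then treat the case where the density of vertices is of order one, and the case where it is large.

\subsection{Martingales associated with hitting probabilities}

For small $\mu>0$, let $q^\mu$ be the tilt of $q$ with mean $1-\mu$, and let $\Phi_\mu$ be its generating function. For $B\subset\Z^d$, call $h_B(y)$ the probability that a branching random walk with offspring law $q^\mu$, started at $y$, visits $B$. Then $h_B=1$ on $B$, while
\begin{equation}\label{eq:h}
1-h_B=\Phi_\mu(1-Ph_B)\ge c\qquad\text{outside }B .
\end{equation}
We define $W_B:=\log\Phi_\mu(1-Ph_B)-\log\Phi(1-Ph_B)$ outside $B$, and $W_B:=0$ on $B$.

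\begin{Lem}\label{lem:mart}
Outside $B$, we have $W_B\ge c\mu Ph_B$ and $|W_B-\mu Ph_B|\le C\mu(Ph_B)^2$. Let $\mathcal U_k$ be the event that no vertex revealed up to step $k$ lies in $B$. Then
\[
Z^B_k:=\1_{\mathcal U_k}\exp\Big(\sum_{j\le k}W_B(Y_j)\Big)\prod_{y\in M_k}(1-h_B(y))
\]
is a martingale under the critical law $\Pb$, the product being taken with multiplicity.
\end{Lem}

\begin{proof}
Write $\Phi_\mu(z)=\Phi(e^{-\theta}z)/\Phi(e^{-\theta})$, where $\theta\sim\mu/\sigma^2$. The function $w(s):=\log\Phi_\mu(1-s)-\log\Phi(1-s)$ satisfies $w(0)=0$ and $w(1)=O(\mu)$. With $t=\log(1-s)$, its derivative is $(\Lambda'(t)-\Lambda'(t-\theta))/(1-s)$. This is nonnegative, and equal to $\mu(1+O(s))$ for $s\le1/2$. The two bounds follow.

When a vertex at $y\notin B$ is explored, the product of $1-h_B$ over its children has expectation $\Phi(1-Ph_B(y))=e^{-W_B(y)}(1-h_B(y))$, by \eqref{eq:h}. This product vanishes if a child lies in $B$. The martingale property follows.
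\end{proof}

\subsection{The case of a bounded density}

Let $k_\eps$ be the density of $\eps\mathsf B_T$, where $\mathsf B$ is a Brownian motion with covariance $\mathrm{Id}/d$ and $T$ is an independent standard exponential variable.

\begin{Prop}\label{prop:replace}
Let $d\ge5$ and $L=n^{1/d}$. For every $\delta>0$ there is $c_\delta>0$ such that, for all $\eps>0$,
\[
\limsup_{n\to\infty}\frac{L^4}n\log\Pb_n\big(|R/n-V(k_\eps*\nu)|>\delta\big)\le-c_\delta\,\eps^{-4}.
\]
\end{Prop}

\begin{proof}
We take $\mu:=(\eps L)^{-2}$, and write $h,W$ for $h_{\{0\}},W_{\{0\}}$. Both functions are even.

\step1{The limit of the kernel $W$}
The sum $\sum_yh(y)$ is the expected range of the subcritical walk, whose expected size is $1/\mu$. Given that its size is $m$, this walk has law $\Pb_m$. Its size-biased size tends to infinity in probability as $\mu\to0$. So \eqref{eq:LLN} gives $\mu\sum_yh(y)\to\kappa$.

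Let $s:=h-(1-\mu)Ph$, so that $h=G_\mu*s$ and $\sum_ys(y)\to\kappa$. We have $h\le G$ and $Ph\le G$, so \eqref{eq:h} gives $|s|\le CG^2$, which is summable. By the local limit theorem, $\|\mu G_\mu(\cdot-z)-\mu G_\mu\|_1\to0$ for each $z$, and $L^d\mu G_\mu(\lfloor L\,\cdot\rfloor)\to k_\eps$ in $L^1(\R^d)$. Hence $\|\mu h-\kappa\mu G_\mu\|_1\to0$. By Lemma~\ref{lem:mart}, $\|W-\mu Ph\|_1\le C\mu$. We conclude that
\begin{equation}\label{eq:kernel}
L^dW(\lfloor L\,\cdot\rfloor)\longrightarrow\kappa k_\eps\qquad\text{in }L^1(\R^d).
\end{equation}
Set $A_k(x):=\sum_{j\le k}W(Y_j-x)$ and $A:=A_n$. From \eqref{eq:kernel} we get, uniformly on $\{N=n\}$,
\begin{equation}\label{eq:A}
\sum_xA(x)\le Cn,\qquad\sum_x\big(1-e^{-A(x)}\big)=nV(k_\eps*\nu)+o(n).
\end{equation}

\step2{Concentration for a deterministic weight}
Fix $M\ge1$. Let $Z_k(x)$ be the martingale $Z^{\{x\}}_k$, stopped at the first step where $A_k(x)\ge M$. For $n$ large, $0\le Z_k(x)\le e^{M+1}$. If $y_1,\dots,y_{\xi_k}$ are the positions of the children of the $k$-th vertex, then \eqref{eq:h} gives
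\[
|Z_k(x)-Z_{k-1}(x)|\le Ce^M\Big(W(Y_k-x)+h(Y_k-x)+\sum_ih(y_i-x)\Big).
\]
For a deterministic $w:\Z^d\to[0,1]$, the martingale $S^w_k:=\sum_xw(x)(Z_k(x)-Z_0(x))$ thus has increments bounded by $\Gamma(1+\xi_k)$, where $\Gamma:=Ce^M/\mu$. Since $q$ has an exponential moment, the conditional expectation of $\exp(t(S^w_k-S^w_{k-1})/\Gamma)$ is at most $e^{Ct^2}$ for $|t|\le c$. By Chernoff's bound, for $n$ large,
\begin{equation}\label{eq:chernoff}
\Pb\big(|S^w_n|>\delta n/4\big)\le2\exp\big(-c\,\delta^2e^{-2M}\mu^2n\big).
\end{equation}

\step3{The range as a weighted sum}
We work on $\{N=n\}$. If $A(x)<M$, then $Z_n(x)=e^{A(x)}\1_{\ell(x)=0}$, that is,
\[
\1_{\ell(x)>0}-\big(1-e^{-A(x)}\big)=e^{-A(x)}\big(1-Z_n(x)\big).
\]
There are at most $Cn/M$ other sites, and at these sites both sides are bounded by $1$ in absolute value. We choose $M$, depending only on $\delta$, so that
\begin{equation}\label{eq:weighted}
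\Big|R-\sum_x\big(1-e^{-A(x)}\big)-\sum_xe^{-A(x)}\big(1-Z_n(x)\big)\Big|\le\frac{\delta n}4 .
\end{equation}
Moreover, $|1-Z_n|\le e^{M+1}\min(1,\1_{\ell>0}+A)$, so that $\|1-Z_n\|_2^2\le Ce^{2M}n$.

\step4{Discretization of the weight}
The weight $e^{-A}$ is random, but it is close to one of polynomially many deterministic weights. Let $\eta>0$. Tile $\Z^d$ by cubes of side $\lfloor\eps'L\rfloor$, and let $\bar A$ be the average of $A$ on each cube. By \eqref{eq:kernel}, we can fix $\eps'>0$ such that $\|A-\bar A\|_1\le\eta n$ for $n$ large. Define $w:=\exp(-\eta\lfloor\bar A/\eta\rfloor)$. Then
\[
\|e^{-A}-w\|_2^2\le2\|A-\bar A\|_1+2\eta\|\bar A\|_1\le C\eta n .
\]
As $n=L^d$, both $\|\bar A\|_\infty$ and the number of cubes where $\bar A\ge\eta$ are bounded independently of $n$. By \eqref{eq:kernel}, these cubes lie within distance $2n$ of the origin for $n$ large. So $w$ belongs to a deterministic family of cardinality $n^{O(1)}$.

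We have $\sum_x(1-Z_0(x))=\sum_xh(x)\le1/\mu=o(n)$. By the Cauchy--Schwarz inequality,
\[
\Big|\sum_xe^{-A(x)}\big(1-Z_n(x)\big)+S^w_n\Big|\le Ce^M\sqrt\eta\,n+o(n),
\]
which is less than $\delta n/4$ if $\eta$ is small. We combine this with \eqref{eq:A} and \eqref{eq:weighted}, and use \eqref{eq:chernoff} for each weight of the family. Since $\mu^2n=\eps^{-4}n/L^4$, the result follows.
\end{proof}

\subsection{The case of a large density}

When $L^d=o(n)$, we show that almost all vertices lie in regions that are almost completely visited. Let $K$ and $1/\eps$ be integers, and suppose that $s:=\eps L$ is an integer. We divide the discrete torus $(\Z/KL\Z)^d$ into $(K/\eps)^d$ cubic cells of side $s$. A cell is \emph{$\delta$-porous} if at least a fraction $\delta$ of its sites is not visited by the projected walk.

\begin{Prop}\label{prop:porous}
Let $d\ge1$, $\delta\in(0,1)$, and let $L$ be an admissible scale as above with $L^d=o(n)$. With $c$ independent of $\delta$, $\eps$ and $K$,
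\[
\limsup_{n\to\infty}\frac{L^4}n\log\Pb_n\big(\text{the $\delta$-porous cells carry at least $\delta n$ vertices}\big)\le-c\,\delta^2\eps^{-4}.
\]
\end{Prop}

\begin{proof}
A union bound over the set of unvisited sites would be too costly. We rather sample a few of these sites and use them as traps. Let
\[
\mu:=s^{-2},\qquad g:=\sum_{j<2s^2}p_j,\qquad k:=\lceil s^{d-4}\|g\|_2^2\rceil .
\]
We have $\|g\|_2^2\le C\sum_{j\le4s^2}(1+j)^{1-d/2}$. So $k$ is $O(1)$ for $d\le3$, $O(\log L)$ for $d=4$, and $O(L^{d-4})$ for $d\ge5$. In all cases $k=o(n/L^4)$.

Let $Q\subset\Z^d$ be a cube of side $s$. For $x_1,\dots,x_k\in Q$, put $\beta:=\sum_i\delta_{x_i}$. We call these points \emph{spread} if
\[
\|g*\beta\|_2^2\le10k^2s^{4-d}/\delta .
\]
If they are independent and uniform on a set $S\subset Q$ with $|S|\ge\delta s^d$, then the expectation of the left-hand side is at most $k\|g\|_2^2+k^2\|g\|_1^2/|S|\le5k^2s^{4-d}/\delta$. They are then spread with probability at least $1/2$.

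\step1{Spread points are easy to hit}
Suppose that the points are spread, and let $y$ be within distance $1$ of $Q$. Consider the walk with offspring law $q^\mu$ started at $y$. Let $X$ be the sum of $\beta$ over the positions of its vertices of generations in $[s^2,2s^2)$. By the local limit theorem, $\E X\ge cks^{2-d}$. Decomposing pairs of vertices according to their last common ancestor, we find
\[
\E X^2\le C\sum_{j<2s^2}\sum_zp_j(z-y)f_j(z)^2,\qquad
f_j:=\sum_{\max(j,s^2)\le i<2s^2}p_{i-j}*\beta .
\]
For $j\le s^2/2$, we use $f_j\le Cks^{2-d}$. For $j>s^2/2$, we use $p_j\le Cs^{-d}$ and $f_j\le g*\beta$. This gives $\E X^2\le Ck^2s^{6-2d}/\delta$. Hence, for every set $B$ containing the points,
\begin{equation}\label{eq:hit}
h_B(y)\ge(\E X)^2/\E X^2\ge c\,\delta\mu .
\end{equation}

\step2{Sampling the traps}
Fix a family $\mathcal F$ of cells. Let $B\subset\Z^d$ be a $KL$-periodic set containing $k$ spread points in each cell of $\mathcal F$. By \eqref{eq:hit} and Lemma~\ref{lem:mart}, $W_B\ge c\delta\mu^2$ on these cells, outside $B$. Since $\E Z^B_n\le1$,
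\[
\Pb\big(N=n,\ \ell(B)=0,\ \mathcal F\text{ carries at least }\delta n\text{ vertices}\big)\le\exp(-c\,\delta^2\mu^2n).
\]
Let $\mathcal A$ be the event that $N=n$, that the cells of $\mathcal F$ are $\delta$-porous, and that they carry at least $\delta n$ vertices. Independently of the tree, draw $k$ independent uniform points in each cell of $\mathcal F$. Given any realization of $\mathcal A$, with probability at least $(\delta^k/2)^{|\mathcal F|}$ these points are all unvisited and are spread in each cell. By Fubini's theorem,
\[
(\delta^k/2)^{|\mathcal F|}\,\Pb(\mathcal A)\le\exp(-c\,\delta^2\mu^2n).
\]
The number of cells does not depend on $n$, and $k=o(n/L^4)$. We conclude by summing over $\mathcal F$.
\end{proof}

\section{From competitors to branching random walks}\label{sec:lower}

We now associate with a competitor $u$ a set of trees with $n$ vertices, profile $u$ and cost $J(u)$. Following \cite{BL}, we choose the branching mechanism of least entropy among those having the required growth rate. There are two difficulties: the growth rate is singular at the boundary of the support, and the size of the tree must be exactly $n$.

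Let $\beta(t):=(1-t^2)_+^4$, and let $b_\eps$ be the probability density proportional to $\prod_{i\le d}\beta(x_i/\eps)$. Since $|\beta''|\le C\sqrt\beta$, we have $J(b_\eps)<\infty$.

\begin{Def}
A \emph{regular competitor} is a density $u=b_\eps*v$, where $\eps>0$, $v\in\cD$, and $\{v>0\}$ is an open ball. The set $U:=\{u>0\}$ is then open, bounded and convex.
\end{Def}

\begin{Rem}\label{rem:regular}
Every $v\in\cD$ is an $L^1$ limit of regular competitors $u$ with $\limsup J(u)\le J(v)$. If $\supp v$ is contained in an open ball, we can require the same of $\supp u$. Indeed, take $u=b_\eps*((1-\theta)v+\theta v_1)$, where $v_1\in\cD$ and $\{v_1>0\}$ is an open ball containing $\supp v$. Then $J(u)\le J(v)+\theta J(b_\eps)$, and we let $\theta\to0$ before $\eps\to0$.
\end{Rem}

\begin{Prop}\label{prop:lower}
Let $u$ be a regular competitor, $L$ an admissible scale and $\delta>0$. There are points $y_n\in\Z^d$ and events $\mathcal A_n$ with
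\[
\liminf_{n\to\infty}\frac{L^4}n\log\Pb_n(\mathcal A_n)\ge-J(u)
\]
and with the following property. On $\mathcal A_n$, the translate of $\nu$ by $y_n/L$ is supported within distance $\delta$ of $U$, and it converges weakly to $u$, uniformly over $\mathcal A_n$.
\end{Prop}

\begin{proof}
In this proof the constants may depend on $u$ and $\delta$. We write $f_L:=f(\cdot/L)$, and $\Pb^y$ for the law of the critical walk started at $y$.

\step1{The modified branching mechanism}
On the finite set $S:=\{y:Pu_L(y)>0\}$, define $a:=u_L/Pu_L$. We claim that
\begin{equation}\label{eq:a}
a\le1+CL^{-2},\qquad(1-a)^2Pu_L\le CL^{-4}.
\end{equation}
For small $\tau$, let $\bar\beta(t):=(\beta(t+\tau)+\beta(t-\tau))/2$. The function $\beta$ is convex on each component of $\{|t|\ge2/5\}$ and positive on $(-1,1)$, so $\beta\le(1+C\tau^2)\bar\beta$. Since $|\beta''|\le C\sqrt\beta$ and $\beta\le C\bar\beta(t)$ on $[t-\tau,t+\tau]$, we also have $(\bar\beta-\beta)^2\le C\tau^4\bar\beta$. Applying this to each coordinate gives \eqref{eq:a} for all translates of $b_\eps$. It extends to $u=b_\eps*v$ by linearity and the Cauchy--Schwarz inequality. Furthermore,
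\[
L^2\big(a(y)-1\big)-r(y/L)\longrightarrow0,\qquad r:=-\frac{\Delta u}{2d\,u},
\]
uniformly for $y/L$ in compact subsets of $U$.

If $a(y)\ge1/2$, let $q^y$ be the tilt of $q$ with mean $a(y)$. Otherwise, let $q^y$ be the mixture, with mean $a(y)$, of $\delta_0$ and of the tilt with mean $1/2$. These laws have bounded second moments, and give mass at least $c\,a(y)$ to $\{k\ge2\}$. Call $e(y)$ the relative entropy of $q^y$ with respect to $q$. Both $e(y)$ and the variance of $\log(q^y_k/q_k)$ under $q^y$ are at most $C(1-a(y))^2$. Also, $L^4e(y)-r(y/L)^2/(2\sigma^2)\to0$ uniformly for $y/L$ in compact subsets of $U$.

Let $\pi$ be the probability measure proportional to $Pu_L$. Let $\Q$ be the law of the branching random walk whose root has law $\pi$, and in which a vertex at $y$ reproduces according to $q^y$. This walk stays in $S$, because only the vertices with $u_L>0$ have children. Its mean operator $f\mapsto aPf$ fixes the function $u_L$ and the measure $\pi$. In particular, \emph{the expected occupation measure of each generation is exactly $\pi$}.

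\step2{The probability of a large tree}
Let $s_j(y)$ be the probability that generation $j$ is not empty, when the root is at $y$. Since $(1-t)^k\ge1-kt+t^2$ for $k\ge2$ and $t\in[0,1]$, we have $s_{j+1}\le aPs_j-c\,a(Ps_j)^2$. The measure $a\pi$ is a probability, so Jensen's inequality gives $\cg s_{j+1},\pi\cd\le\cg s_j,\pi\cd-c\cg s_j,\pi\cd^2$. Hence
\begin{equation}\label{eq:kolm}
\Q(\text{generation $j$ is not empty})\le C/j .
\end{equation}
Let $X_j$ be the sum of $u_L$ over generation $j$. It is a martingale with mean $\cg u_L,\pi\cd\ge c$, and $\E_\Q X_j^2\le C(1+j)$. We now set
\[
H:=\lceil\sqrt n/\log n\rceil,\qquad\text{so that }H/L^2\to\infty .
\]
The variable $T:=\sum_{H\le j<2H}X_j$ satisfies $\E_\Q T\ge cH$, $\E_\Q T^2\le CH^3$ and $\Q(T>0)\le C/H$. For $c_0$ small, it follows that $\E_\Q[T;T\ge c_0H^2]\ge cH/2$, and then $\Q(T\ge c_0H^2)\ge c/H$ by the Cauchy--Schwarz inequality. We have $T\le\|u\|_\infty N$. Using \eqref{eq:kolm} again, we find $c_1,c_2>0$ and an integer $C_1$ such that
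\begin{equation}\label{eq:large}
\Q(\mathcal B)\ge c_2/H,\qquad\mathcal B:=\{N\ge c_1H^2,\text{ and the height is less than }C_1H\}.
\end{equation}

\step3{The profile and the cost of a large tree}
For $f\ge0$, we have $\E_\Q[\cg f,\ell\cd;\mathcal B]\le C_1H\cg f,\pi\cd$. We first use this with $f=1$. By Markov's inequality, we can impose $N\le C_2H^2$ by removing from $\mathcal B$ a probability at most $c_2/(4H)$.

Next, let $f_\alpha:=(1+L^4e)\1_{u_L<\alpha}$ on $S$. By \eqref{eq:a}, $\pi(y)(1+L^4e(y))\le CL^{-d}$. Since $|\partial U|=0$, we get $\cg f_\alpha,\pi\cd\le\omega(\alpha)$ for $n$ large, where $\omega(\alpha)\to0$ as $\alpha\to0$. Choose $\alpha_i\downarrow0$ with $C_1\sum_i\sqrt{\omega(\alpha_i)}\le c_2/4$. For any finite number of indices $i$ and $n$ large, we can then impose
\begin{equation}\label{eq:layer}
\cg f_{\alpha_i},\ell\cd\le\sqrt{\omega(\alpha_i)}\,H^2
\end{equation}
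by removing a further probability at most $c_2/(4H)$.

Finally, we use martingales summed over the vertices of the generations less than $C_1H$, whose expected number is $C_1H$. For $\psi\in C_c^\infty(U)$, let $D_\psi$ be the sum over these vertices of the centred sums of $\psi_L$ over their children. Let $D'$ be the sum of the centred variables $\log(q^{Y_k}_{\xi_k}/q_{\xi_k})-e(Y_k)$. The variance of $D_\psi$ is at most $C_\psi H$. By \eqref{eq:a}, the variance of $D'$ is at most $CH/L^4$. On $\mathcal B$, with the root at $y$,
\[
D_\psi=\cg\psi_L-aP\psi_L,\ell\cd-\psi_L(y),\qquad
\log\frac{d\Q(\,\cdot\,|Y_1=y)}{d\Pb^y}=\cg e,\ell\cd+D' .
\]
Let $t_n:=(H/L^2)^{1/2}$. By Chebyshev's inequality, each of the bounds
\begin{equation}\label{eq:fluct}
|D_\psi|\le t_nH,\qquad|D'|\le t_nH/L^2
\end{equation}
fails with probability $o(1/H)$.

Take a sequence $(\psi_i)$ in $C_c^\infty(U)$ such that each element of $C_c^\infty(U)$ is a $C^2$ limit of some of its terms, with supports in a common compact subset of $U$. Call a tree \emph{good} if it belongs to $\mathcal B$, has $N\le C_2H^2$, and satisfies \eqref{eq:layer} and \eqref{eq:fluct} for $\alpha_i,\psi_i$ with $i\le i_n$. If $i_n\to\infty$ slowly enough, a tree is good with $\Q$-probability at least $c_2/(4H)$.

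Consider any sequence of good trees, and a weak limit point $\nu_\infty$ of their measures $\nu$. By \eqref{eq:layer}, $\nu_\infty$ is carried by $U$. The functions $L^2(aP\psi_L-\psi_L)$ and $(\frac1{2d}\Delta\psi+r\psi)_L$ are uniformly close, and $L^2t_nH/N\to0$. So \eqref{eq:fluct} shows that $\frac1{2d}\Delta\nu_\infty+r\nu_\infty=0$ in $U$. By elliptic regularity, $\nu_\infty=fu$, where $f\ge0$ is smooth and $\operatorname{div}(u^2\nabla f)=0$. Testing this equation against $\chi^2/(1+f)$, for $\chi\in C_c^\infty(U)$, gives
\[
\int u^2\chi^2|\nabla\log(1+f)|^2\le4\int u^2|\nabla\chi|^2 .
\]
Take $\chi=\theta(u/\alpha)$, with $\theta$ as in Lemma~\ref{lem:cut}. The right-hand side is at most $C\int_{\{\alpha\le u\le2\alpha\}}|\nabla u|^2$, which tends to $0$ with $\alpha$. As $U$ is connected, $f$ is constant, and $\nu_\infty=u$.

Thus $\nu\to u$ uniformly over good trees. By \eqref{eq:layer} again,
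\[
\limsup\frac{L^4}N\cg e,\ell\cd\le\int\frac{r^2u}{2\sigma^2}=J(u),
\]
while $D'=o(N/L^4)$. By the pigeonhole principle, there are $y=y_n\in S$ and $m\in[c_1H^2,C_2H^2]$ such that
\begin{equation}\label{eq:piece}
\Pb^y(N=m,\text{ and the tree is good})\ge cH^{-3}\exp\big(-(J(u)+o(1))m/L^4\big).
\end{equation}

\step4{Reaching exactly $n$ vertices}
We glue good trees, and complete them with small unmodified ones. Set
\[
j_1:=\lfloor n/m\rfloor-2,\qquad M:=\lfloor(\delta L/(2K_0))^4\rfloor,\qquad j_2:=\lceil8m/M\rceil .
\]
Note that $m$ is of order $n/\log^2n$, and that $m/M\to\infty$.

Fix $k\ge2$ with $q_k>0$. With a positive probability, a vertex at $y$ has $k$ children and $k^2$ grandchildren, all the latter being at $y$. Iterating, we obtain a deterministic skeleton rooted at $y$, with $j_1+j_2$ marked leaves at $y$ whose offspring is left unspecified. It has $m_0=O(j_1+j_2)=o(m)$ vertices and probability at least $e^{-Cm_0}$.

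On $j_1$ marked leaves we require a good tree of size $m$. For $n$ large, the number $n-m_0-j_1(m-1)$ of missing vertices lies in $[m,4m]$. So we can write it as $\sum_{i\le j_2}(m_i-1)$, with $M/10\le m_i\le M$. On the $i$-th remaining leaf, we require a tree of size $m_i$ staying within distance $\delta L/2$ of $y$. By (F1) and (F2), this has probability at least $cM^{-3/2}$.

The resulting tree has $n$ vertices, all within distance $\delta L$ of $LU$. All but $o(n)$ of them belong to good trees, so its profile converges to $u$. By \eqref{eq:piece} and independence, the logarithm of the probability of this construction is at least
\[
-(J(u)+o(1))\frac n{L^4}-C(j_1+j_2)\log n .
\]
Now $j_1\log n=O(\log^3n)$ and $j_2\log n=O(n/(L^4\log n))$ are both $o(n/L^4)$. We conclude by translating the root to the origin.
\end{proof}

\section{Proofs of the main results}\label{sec:end}

It remains to put together the results of the previous sections.

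\begin{proof}[Proof of Theorem~\ref{thm:cheese}]
The properties of $I$ follow from Proposition~\ref{prop:I}. We take $L=n^{1/d}$, which is admissible and gives $n/L^4=n^{(d-4)/d}$.

\step1{Upper bound}
Let $\eta>0$ and $A:=I(b)+1$, and take $K$ from Lemma~\ref{lem:cut}. Let $\bar k_\eps$ be the projection of $k_\eps$ on $\T_K$, and let $\mathcal C$ be the set of probability measures $m$ on $\T_K$ with $V(\bar k_\eps*m)\le b+\eta$. It is closed, since convolution with an $L^1$ kernel turns weak convergence into $L^1$ convergence.

If $R\le bn$ and $|R/n-V(k_\eps*\nu)|\le\eta$, then $\bar\nu\in\mathcal C$, because $V$ does not increase under projection. If $m\in\mathcal C$ and $J(m)\le A$, then Lemma~\ref{lem:cut}, applied to $\bar k_\eps*m$, gives $J(m)\ge I(b+2\eta)-\eta$. By Propositions~\ref{prop:upper} and~\ref{prop:replace},
\[
\limsup_{n\to\infty}\frac{L^4}n\log\Pb_n(R\le bn)\le-\min\big(A,\ I(b+2\eta)-\eta,\ c_\eta\eps^{-4}\big).
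\]
We let $\eps\to0$ and then $\eta\to0$, using the continuity of $I$.

\step2{Lower bound}
Let $\eta>0$. By the continuity of $I$ and Remark~\ref{rem:regular}, there are a regular competitor $u$ and $\delta>0$ such that $J(u)\le I(b)+\eta$ and $V(u)<b-2\delta$. Choose $\eps$ so small that $V(k_\eps*u)<b-2\delta$ and $c_\delta\eps^{-4}>J(u)$. On the event $\mathcal A_n$ of Proposition~\ref{prop:lower}, we have $V(k_\eps*\nu)\le b-\delta$ for $n$ large. The exceptional event of Proposition~\ref{prop:replace} has a probability negligible with respect to $\Pb_n(\mathcal A_n)$. Hence $\Pb_n(R\le bn)\ge\Pb_n(\mathcal A_n)/2$ for $n$ large, and we let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
The scale $L=r_n^{1/d}$ is admissible, and $L^d=o(n)$.

\step1{Upper bound}
Let $\eta\in(0,1/2)$ and $A:=\lambda_d+1$. Take $K$ and $\delta_*$ from Lemma~\ref{lem:cut}, and set $\delta:=\eta\min(1,\delta_*)$. Let $1/\eps$ be an integer, and round $L$ up to a multiple of $1/\eps$. This does not change $L^4/n$ asymptotically.

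If $R\le L^d$, the cells that are not $\delta$-porous have total rescaled volume at most $1/(1-\delta)\le1+2\eta$. Outside the event of Proposition~\ref{prop:porous}, the measure $\bar\nu$ therefore belongs to the following closed set $\mathcal C$. It consists of the probability measures giving mass at least $1-\delta$ to some union of closed cubes of the $\eps$-grid, of volume at most $1+2\eta$.

If $m\in\mathcal C$ and $J(m)\le A$, the density $u$ of $m$ satisfies $|\{u\ge\delta_*\}|\le1+2\eta+\delta/\delta_*\le1+3\eta$. By Lemma~\ref{lem:cut} and Proposition~\ref{prop:FK}, $J(m)\ge\lambda_d(1+4\eta)^{-4/d}-\eta$. We apply Propositions~\ref{prop:upper} and~\ref{prop:porous}, and let $\eps\to0$ and then $\eta\to0$.

\step2{Lower bound}
Let $\eta>0$. By Proposition~\ref{prop:FK}, scaling and Remark~\ref{rem:regular}, there is a regular competitor $u$ with $J(u)\le\lambda_d+\eta$, supported in a ball of volume less than $1$. If $\delta$ is small, then $R\le L^d$ on the event $\mathcal A_n$ of Proposition~\ref{prop:lower}, for $n$ large. We let $\eta\to0$.
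\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DV}]
Let $a_n:=n^{d/(d+4)}$. For each $t>0$, Theorem~\ref{thm:small} gives $a_n^{-1}\log\Pb_n(R\le ta_n)\to-\lambda_dt^{-4/d}$. We have $\E_n[e^{-\beta R}]\ge e^{-\beta ta_n}\Pb_n(R\le ta_n)$ and, for $\eta>0$ and any integer $j$,
\[
\E_n[e^{-\beta R}]\le e^{-\beta j\eta a_n}+\sum_{i=1}^je^{-\beta(i-1)\eta a_n}\,\Pb_n(R\le i\eta a_n).
\]
Letting $n\to\infty$, then $j\to\infty$ and $\eta\to0$, we see that the limit in the statement is $-\min_{t>0}(\beta t+\lambda_dt^{-4/d})$. This is the announced constant.
\end{proof}

\end{document}
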